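\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{theorem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\N{\mathcal N}
\def\qed{\hfill$\square$\medskip}

\begin{document}

\title{Algebraicity of Polyhedral K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a polyhedral K\"ahler manifold of any dimension, with any conical angles, is a normal complex space. A closed one is K\"ahler, and it is fibred in flat manifolds over an algebraic base. It is itself algebraic if it is simply connected or has non-zero Euler characteristic. We also prove a converse, which identifies compact polyhedral K\"ahler spaces with a class of flat singular K\"ahler metrics. These results confirm three expectations of Panov. His smoothing conjecture for polyhedral symplectic $4$-manifolds, on the other hand, is shown to be false.
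\end{abstract}

\tableofcontents

\section{Introduction and results}

We begin with the definitions. A {\it polyhedral space} $P$ of dimension $d$ is a connected, locally finite simplicial complex whose maximal simplices have dimension $d$ and carry Euclidean metrics that agree on common faces. We give $P$ the length metric and assume that it is complete. A neighborhood of a point $x$ is isometric to a neighborhood of the vertex in a polyhedral cone $C_x$, the {\it tangent cone} at $x$. The point is {\it regular} if $C_x=\R^d$, and $P^\circ$ denotes the set of regular points. A {\it singular face} is a simplex of dimension $d-2$ whose conical angle differs from $2\pi$.

We call $P$ {\it normal} if $P\setminus P^\circ$ has dimension at most $d-2$ and does not disconnect any connected open set. Every $PL$ manifold is normal. A normal space is the completion of $P^\circ$, and its distances do not change if a subcomplex of codimension $2$ is removed.

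\begin{definition}
A {\it polyhedral K\"ahler space} ($PK$ space) of complex dimension $n$ is a normal polyhedral space $P$ of dimension $2n$ with a parallel orthogonal complex structure $J$ on $P^\circ$, such that every singular face is a piece of a complex hyperplane in each adjacent $2n$-simplex. If $P$ is a $PL$ manifold we call it a {\it $PK$ manifold}.
\end{definition}

$PK$ manifolds were introduced by Panov [P]. The condition on a face is automatic unless its angle is a multiple of $2\pi$. The definition involves only linear algebra on simplices, and the basic problem is to decide how much complex geometry it contains. In Section 8 of [P] three expectations are formulated: that the complex structure extends over the metric singularities in every dimension, that $PK$ surfaces are K\"ahler, and that non-algebraic $K3$ surfaces have no $PK$ metric. We prove all three, the last two as special cases of statements valid in every dimension.

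{\bf Known results.} Polyhedral metrics on curves were classified by Troyanov [Tr]. Panov proved that a $PK$ manifold of real dimension $4$ is a smooth complex surface, and classified its singularities [P]. In higher dimensions the existing work goes from complex geometry to metrics. Starting from hyperplane arrangements, Couwenberg, Heckman and Looijenga [CHL], Shen [Sh], and de Borbon and Panov [BP1, BP2] construct flat and constantly curved cone metrics, extending the examples of Thurston [Th]. Analytic structures on metric limits of smooth K\"ahler manifolds were obtained by Donaldson and Sun [DS] and by Liu and Sz\'ekelyhidi [LS]. Their method needs a lower bound on Ricci curvature, which fails as soon as one conical angle exceeds $2\pi$.

\subsection{The complex structure}

Let $\mathcal O_P$ be the sheaf of continuous functions on $P$ that are holomorphic on $P^\circ$.

\begin{theorem}\label{analytic}
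Let $P$ be a $PK$ space. Then $(P,\mathcal O_P)$ is a normal complex space. Every tangent cone is a product $C_x=\C^{k(x)}\times C'_x$, where $C'_x$ is a $PK$ cone that does not split off a line. For every $j$ the set $P_j=\{x: k(x)\le j\}$ is analytic of dimension at most $j$.
\end{theorem}

So all strata of the metric are complex, and there are no singularities of odd codimension. The complex space can be singular even when $P$ is a manifold, as the Brieskorn examples in [P, Section 8] show. The local models are described by the next theorem, which extends the linear coordinates of [P, Theorem 1.7].

\begin{theorem}\label{cones}
Every $PK$ cone is biholomorphic to a normal affine variety in some $\C^N$, in such a way that the dilatation by $t>0$ acts as
$$(z_1,\dots,z_N)\mapsto(t^{a_1}z_1,\dots,t^{a_N}z_N),\qquad a_i>0 .$$
If the cone is smooth as a complex space, the variety is $\C^n$.
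\end{theorem}

Put $dd^c=\frac i2\partial\bar\partial$ and let $\omega$ be the K\"ahler form of the flat metric. Near a point $x$ it has the continuous potential $d(x,\cdot)^2$. A {\it K\"ahler form} on a complex space is one given locally by smooth strictly plurisubharmonic (psh) potentials whose differences are real parts of holomorphic functions.

\begin{theorem}\label{kahler}
On a compact $PK$ space there is a continuous function $\varphi$ such that $\omega+dd^c\varphi$ is a K\"ahler form.
\end{theorem}

\subsection{Algebraicity}

A flat complex torus is a $PK$ manifold, and it need not be algebraic. We show that tori are the only source of this phenomenon. Let $\N\subset TP^\circ$ be the largest parallel sub-bundle tangent to all singular faces. Its fibre at a point is the intersection of the hyperplanes of all singular faces, transported to that point along all possible paths. In particular $\N$ is a complex sub-bundle.

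A compact complex space of dimension $m$ is called {\it Moishezon} if it has $m$ algebraically independent meromorphic functions, or equivalently if it is bimeromorphic to a projective variety.

\begin{theorem}\label{algebraic}
Let $P$ be a closed $PK$ manifold of complex dimension $n$, and let $k$ be the complex rank of $\N$. There is a holomorphic map of $P$ onto a normal Moishezon space of dimension $n-k$, all of whose fibres are compact flat K\"ahler manifolds of dimension $k$ tangent to $\N$. In particular, $P$ is Moishezon if $\N=0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $P$ be a closed $PK$ manifold.

1) The group $\pi_1(P)$ is the fundamental group of a compact K\"ahler manifold.

2) Suppose that $\chi(P)\ne0$, or that $\pi_1(P)$ has no infinite normal abelian subgroup, or that some tangent cone does not split off a line. Then $P$ is Moishezon. If moreover the complex space $P$ is smooth, or has rational singularities, then it is projective.

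3) A $K3$ surface that carries a $PK$ metric is projective.
\end{corollary}

\subsection{Reconstruction of $PK$ spaces from flat metrics}

Theorems \ref{analytic} and \ref{kahler} have a converse. Together with them it describes compact $PK$ spaces without any reference to triangulations.

\begin{theorem}\label{converse}
Let $X$ be a connected normal compact complex space with a K\"ahler form $\omega_0$. Let $\omega=\omega_0+dd^c\varphi$ be a positive current with $\varphi$ bounded. Suppose that

a) $\omega$ is a smooth flat K\"ahler metric outside a nowhere dense analytic set $Z$ that contains the singular points of $X$;

b) whenever the developing map extends holomorphically across a general point of a hypersurface $H\subset Z$ and is ramified along $H$, it maps $H$ locally into a hyperplane.

Then the completion of $(X\setminus Z,\omega)$ is a compact $PK$ space, and the inclusion of $X\setminus Z$ extends to a biholomorphism of $X$ onto this space. Every compact $PK$ space is obtained in this way.
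\end{theorem}

Condition b) concerns only the angles $4\pi,6\pi,\dots$, and it mirrors the condition on faces in Definition 1.1. Nothing is assumed about the shape of $Z$. Earlier results of this kind treat transversal smooth curves on surfaces [P, Theorem 4.13] and hyperplane arrangements [BP1, BP2]. As an example, the singular Ricci-flat metric of a projective klt pair $(X,\Delta)$ with $\Delta\ge 0$ and $K_X+\Delta\equiv0$ has bounded potentials [EGZ], and its volume form does not vanish along any divisor. So if this metric is flat, it is polyhedral.

\subsection{Polyhedral symplectic manifolds}

Panov also defined polyhedral symplectic $4$-manifolds and conjectured that each of them has a symplectic smoothing [P, Section 8]. This would be the symplectic counterpart of Theorem \ref{kahler}. We recall the definition in Section 6 and give a short counterexample.

\begin{theorem}\label{symplectic}
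There is a closed polyhedral symplectic $4$-manifold that admits no almost complex structure, and hence no symplectic structure.
\end{theorem}

Theorems \ref{analytic}--\ref{kahler} are proved in Sections 2 and 3, Theorem \ref{algebraic} in Section 4, and Theorem \ref{converse} in Section 5.

\section{Vector fields on polyhedral cones}

In this section we show that parallel fields and the rotation field of a $PK$ cone can be integrated through the singularities.

Let $C$ be a normal polyhedral cone with vertex $0$. Denote by $r$ the distance to $0$ and by $e$ the {\it Euler field}, which generates the dilatations. On $C^\circ$ we have $\nabla e={\rm Id}$ and $|e|=r$. A vector field on $C^\circ$ is {\it complete} if it generates a one-parameter group of isometries of $C$. Parallel fields commute, so the complete parallel fields form a vector space $E(C)$.

For a parallel field $v$ the function $h_v=\langle e,v\rangle$ has gradient $v$. It extends to $C$ and is linear on simplices. The flows of the fields $v\in E(C)$ and the functions $h_v$ give an isometric splitting
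$$C=E(C)\times C',\qquad E(C')=0,$$
where the normal cone $C'$ is the common zero set of these functions.

Take $x\in C$ and identify a neighborhood of $x$ with a neighborhood of the vertex of $C_x$. If $e_x$ is the Euler field of $C_x$, then
\begin{equation}\label{euler}
e=e_x+w_x,\qquad w_x\in E(C_x).
\end{equation}
Indeed, $w_x=e-e_x$ is parallel, and its local flow is obtained by composing dilatations centered at $0$ and at $x$. We have $E(C)\subset E(C_x)$. By (\ref{euler}) the inclusion is strict if $x\notin E(C)\times\{0\}$.

The function $h_v$ is used below in the way suggested by the second proof of [P, Proposition 3.5].

\begin{lemma}\label{parallel}
A parallel field $v$ on $C^\circ$ that is tangent to all singular faces belongs to $E(C)$.
\end{lemma}

{\bf Proof.} We use induction on $c=\dim C'$. Elements of $E(C)$ are tangent to the singular faces, so we can subtract from $v$ its projection to $E(C)$ and pass to $C'$. Thus we assume $E(C)=0$ and have to prove that $v=0$. The case $c=0$ is empty and $c=1$ does not occur for a normal cone. If $c=2$, the vertex is a singular face, and so $v=0$.

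Let $c\ge3$ and suppose that $|v|=1$. Write $h=h_v$. By induction $v\in E(C_x)$ for all $x\neq0$, so $v$ generates a local flow of isometries on $C\setminus0$. Along this flow $\dot h=1$ and $(r^2)\dot{}=2h$. Hence $r^2-h^2$ is constant.

Put $A=\{r=|h|\}$. If $x\in A\setminus0$, then $w_x=h(x)v$, and near $x$ the function $r^2-h^2$ is the squared distance in $C_x$ to the line spanned by $v$. So $A\setminus 0$ is a finite union of rays. A trajectory that starts outside $A$ stays away from the vertex, and therefore exists for all time. We get a one-parameter group of isometries of $C\setminus A$. Since $A$ has codimension at least $2$, the completion of $C\setminus A$ is $C$. Thus $v\in E(C)$, a contradiction. \qed

\begin{corollary}\label{split}
If $C$ is a $PK$ cone, then $E(C)$ is invariant under $J$. So $C=\C^k\times C'$, where $C'$ is a $PK$ cone with $E(C')=0$.
\end{corollary}

{\bf Proof.} If $v$ is tangent to all singular faces then so is $Jv$. \qed

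\begin{lemma}\label{reeb}
On a $PK$ cone the field $Je$ is complete. Its flow preserves $J$ and $r$ and commutes with the dilatations.
\end{lemma}

{\bf Proof.} We use induction on the dimension. For $x\ne0$ we have $C_x=\C^k\times C'_x$ with $k\ge1$. By (\ref{euler}), near $x$ the field $Je$ is the sum of a Killing field of $\C^k$ and the corresponding field of $C'_x$. So it generates a local flow of isometries on $C\setminus0$. The flow preserves $r$, hence exists for all time. The remaining claims follow from $\nabla(Je)=J$. \qed

\section{The complex structure and the K\"ahler property}

In this section we prove Theorems \ref{analytic}--\ref{kahler}. For a cone over a smooth Sasakian manifold it is well known how to add the vertex: one perturbs the field $Je$ to a circle action and contracts the zero section of a negative line bundle (see for example [vC]). We run this argument inductively. The additional difficulty is that $\omega$ degenerates along faces with angle larger than $2\pi$, so it does not provide the required strict positivity. We deal with this first.

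We use repeatedly that a continuous function on a normal complex space, which is holomorphic or psh outside a nowhere dense analytic set, is holomorphic or psh everywhere [GR].

\subsection{Strictly plurisubharmonic potentials}

Near a point $x$ of a $PK$ space put $u_x=d(x,\cdot)^2$. On the regular locus the Hessian of $u_x$ is twice the flat metric, so $dd^cu_x=\omega$. If $y$ is close to $x$, then by (\ref{euler}) and Corollary \ref{split} the difference $u_x-u_y$ is, near $y$, a real affine function on the factor $\C^{k(y)}$. So it is the real part of a holomorphic function.

\begin{lemma}\label{strict}
Let $W$ be an open subset of a $PK$ space. Suppose that $(W,\mathcal O)$ is a normal complex space and $W\setminus W^\circ$ is analytic. For every compact $K\subset W$ there is a continuous function $\phi$ on $W$ such that, for all small $\varepsilon>0$, the local potentials $u_x+\varepsilon\phi$ are strictly psh near $K$.
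\end{lemma}

{\bf Proof.} Cover $K$ by finitely many balls $B(x_i,\delta_i)$ such that $B(x_i,3\delta_i)$ is conical and embeds holomorphically in some $\C^N$. Let $\rho_i$ be the restriction of $|z|^2$ to this ball. Let $\chi_i\geq 0$ be a smooth function of $u_{x_i}$, equal to $1$ on $B(x_i,\delta_i)$ and to $0$ outside $B(x_i,2\delta_i)$. Then $d\chi_i$ and $dd^c\chi_i$ are bounded {\it with respect to the flat metric}. Put $\phi=\sum\chi_i\rho_i$.

Fix a smooth Hermitian form $\sigma$ on the complex space $W$. Near $K$ we have $\sum\chi_i\,dd^c\rho_i\ge 2c\,\sigma$ for some $c>0$, and $i\partial\rho_i\wedge\bar\partial\rho_i$ is bounded by a multiple of $\sigma$ on the support of $\chi_i$. For any $t>0$ the Cauchy--Schwarz inequality gives on $W^\circ$
$$i\partial\bar\partial(\chi_i\rho_i)\ge\chi_i\,i\partial\bar\partial\rho_i-t\,i\partial\rho_i\wedge\bar\partial\rho_i-t^{-1}i\partial\chi_i\wedge\bar\partial\chi_i+\rho_i\,i\partial\bar\partial\chi_i .$$
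Choose $t$ small and sum over $i$. The last two terms are bounded by multiples of $\omega$, so near $K$ we get $dd^c\phi\ge c\,\sigma-A\,\omega$ for some $A$. Hence $\omega+\varepsilon\,dd^c\phi\ge\varepsilon c\,\sigma$ for $\varepsilon\le1/A$. The potentials are continuous, so the inequality extends from $W^\circ$ to $W$. \qed

\subsection{Proof of Theorems \ref{analytic} and \ref{cones}}

The splitting of tangent cones is Corollary \ref{split}. The rest of Theorem \ref{analytic} is local, so it is enough to consider a $PK$ cone $C$. We use induction on $n$. For $n\le1$ the cone is a point or $\C$, and both theorems are clear. Let $n\ge2$.

{\bf The complement to the vertex.} For $x\neq0$ the cone $C_x$ is the product of $\C$ and a $PK$ cone of smaller dimension. So $(C\setminus0,\mathcal O)$ is a normal complex space, and the sets $C_j\setminus0$ are analytic in it.

{\bf An action of $\C^*$.} The isometries of $C$ that fix $0$ and preserve $J$ form a compact group. It is a Lie group, since it is a closed group of isometries of the Riemannian manifold $C^\circ$. The closure of the flow of $Je$ in this group is a torus $T$, which acts on $C\setminus0$ by biholomorphisms. Such an action is generated by holomorphic vector fields on $C\setminus 0$, and these have local holomorphic flows [Ka].

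On $C^\circ$ an element $\eta$ of the Lie algebra of $T$ is a Killing field commuting with $e$. So $\eta=Ae$, where $A=\nabla\eta$ is parallel and skew-Hermitian. Choose $\eta$ generating a circle and so close to $Je$ that the eigenvalues of $-JA$ lie in $[\frac12,2]$. Along the flow of $-J\eta$ we have
\begin{equation}\label{speed}
r^2\le (r^2)\dot{}\le4r^2 .
\end{equation}
The set $C^\circ\setminus 0$ is invariant under this flow, because its complement is analytic and $T$-invariant. So the integrated form of (\ref{speed}) holds on all of $C\setminus0$ by continuity, and the flow exists for all time. Thus the circle action extends to a holomorphic action of $\C^*$ on $C\setminus0$. By (\ref{speed}) this action is proper, and $s\cdot x\to0$ as $s\to0$.

{\bf Adding the vertex.} Let $\C^*$ act on $(C\setminus0)\times\C$ by $t(x,s)=(t\cdot x,s/t)$. The action is proper, so the quotient $\hat C$ is a normal complex space [Ho]. The map
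$$\hat C\to C,\qquad (x,s)\mapsto s\cdot x,\qquad (x,0)\mapsto0$$
is continuous and proper, and it is a biholomorphism over $C\setminus0$. The preimage of $0$ is the connected compact hypersurface $Y=(C\setminus0)/\C^*$.

Apply Lemma \ref{strict} to the shell $K=\{\frac12\le r\le2\}$. We get a continuous function close to $r^2$ that is strictly psh near $K$, and we can make it smooth there [Ri]. Its level set near $\{r=1\}$ bounds a strongly pseudoconvex neighborhood of $Y$ in $\hat C$.

Every irreducible compact analytic subset of $\hat C$ of positive dimension lies in $Y$. Indeed, the psh function $r^2$ is constant on such a subset. If the constant were positive, a dilatation would move the subset into $K$, where a strictly psh function exists.

By Grauert's criterion [Gr], a maximal compact analytic set with a strongly pseudoconvex neighborhood can be contracted. Contracting $Y$ we obtain a structure of a normal complex space on $C$. By normality its structure sheaf is $\mathcal O_C$.

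The sets $C_j\setminus0$ are invariant under dilatations and so have no isolated points. By the Remmert--Stein theorem the sets $C_j$ are analytic in $C$. Near each of its points $C_j\setminus C_{j-1}$ coincides with $\C^j\times\{0\}$, which gives the bound on dimension. Theorem \ref{analytic} is proved.

{\bf Linear coordinates.} Let $\mathfrak m$ be the maximal ideal at $0$. Averaging over $T$ we find eigenfunctions $f_1,\dots,f_N\in\mathfrak m$ of $T$ whose classes form a basis of $\mathfrak m/\mathfrak m^2$. They satisfy $(Je)f_i=\sqrt{-1}\,a_if_i$, and so $ef_i=a_if_i$. Since $f_i(0)=0$ we have $a_i>0$. Extend the $f_i$ to $C$ by homogeneity.

The map $(f_1,\dots,f_N)$ is an embedding near $0$, so by homogeneity it is a closed embedding of $C$ in $\C^N$. Its image is invariant under a linear action of $\C^*$ with positive weights, hence is defined by weighted homogeneous polynomials. If $C$ is smooth then $N=n$. \qed

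\begin{corollary}\label{holder}
Holomorphic functions on a $PK$ space are locally H\"older continuous for the polyhedral metric.
\end{corollary}

{\bf Proof.} It is enough to consider the coordinates $f_i$ on a cone. By induction on the dimension they are H\"older on the shell $K$. They are homogeneous of positive degree, so they are H\"older on the unit ball. \qed

\subsection{Proof of Theorem \ref{kahler}}

Apply Lemma \ref{strict} with $K=W=P$. The functions $u_x+\varepsilon\phi$ are continuous and strictly psh, and their differences are locally real parts of holomorphic functions. By a theorem of Varouchas [Va], such a family can be replaced by a family of smooth strictly psh functions with the same differences. The new potentials differ from the $u_x$ by a global continuous function $\varphi$. \qed

\section{Theorem of algebraicity}

In this section we prove Theorem \ref{algebraic} and Corollary \ref{cor}.

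\subsection{A description of the proof}

We first split off the flat factor $\N$ from the universal cover and show that the remaining factor $Q$ has a discrete group of isometries. The base of the fibration is a quotient of $Q$. On $Q^\circ$ we then consider flat complex discs through a given point, and measure how far each of them extends before it meets a singular face. Averaging over the directions gives a psh function with logarithmic growth. It is strictly psh somewhere because no direction is parallel to all the faces. Such a function defines a positive current on a big line bundle.

\subsection{The flat factor}

Let $P$ be a closed $PK$ manifold, $\tilde P$ its universal cover and $\Gamma=\pi_1(P)$.

Note first that $P\setminus P^\circ$ is the union of the closed singular faces. To see this, suppose that $C_x=E\times C'$ has no singular faces and $\dim C'\ge3$. By induction on $\dim C'$ the cone $C'$ is regular off its vertex. Its link is a closed manifold of curvature $1$, which is simply connected because $E$ has codimension at least $3$ in the $PL$ manifold $C_x$. So the link is the unit sphere, contradicting $E(C')=0$.

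\begin{lemma}\label{factor}
There is a $\Gamma$-invariant isometric splitting $\tilde P=\C^k\times Q$, with the first factor tangent to $\N$. Here $Q$ is a $PK$ space on which no non-zero parallel sub-bundle is tangent to all singular faces. The isometry group of $Q$ is discrete and acts properly.
\end{lemma}

{\bf Proof.} The group $\pi_1(\tilde P^\circ)$ is generated by loops around singular faces, and their holonomy is trivial on $\N$. So on $\tilde P^\circ$ the bundle $\N$ is spanned by parallel fields $v$. By Lemma \ref{parallel} each of them generates a local flow of isometries near every point of $\tilde P$. The flow exists for all time because $\tilde P$ is complete. Locally $v$ is the gradient of $\langle e_x,v\rangle$, and since $\tilde P$ is simply connected, $v$ is a gradient globally. These flows and functions give the splitting. The property of $Q$ follows from the maximality of $\N$.

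The group ${\rm Isom}(Q)={\rm Isom}(Q^\circ)$ is a Lie group, and it acts properly because $Q$ is complete and locally compact. Let $\mathfrak g$ be its Lie algebra. Every $\eta\in\mathfrak g$ is a Killing field tangent to the singular faces, and $\nabla\eta$ is parallel. If $\nabla\eta=0$ then $\eta=0$, by the property of $Q$. So $\langle\nabla\eta,\nabla\eta'\rangle$ is an invariant inner product on $\mathfrak g$.

Take an orthonormal basis $\eta_a$ of $\mathfrak g$ and put $f=\sum|\eta_a|^2$. This function is invariant under ${\rm Isom}(Q)$, so it defines a function on $P^\circ$. Its Hessian is parallel and $\Delta f=2\dim\mathfrak g$. Since $P^\circ$ has finite diameter, $\nabla f$ is bounded. The singular set has codimension $2$, so Stokes' formula gives $\int_{P^\circ}\Delta f=0$. Hence $\mathfrak g=0$. \qed

Let $\Gamma'$ be the image of $\Gamma$ in ${\rm Isom}(Q)$. Then $B=Q/\Gamma'$ is a normal compact complex space, and the projection $P\to B$ is holomorphic. Its fibre over the class of $q\in Q$ is $\C^k/\Gamma_q$, where the stabilizer $\Gamma_q\subset\Gamma$ acts freely and properly. The fibre is closed in $P$, so it is a compact flat K\"ahler manifold. It remains to prove that $B$ is Moishezon.

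\subsection{A plurisubharmonic function}

Let $m=n-k>0$. Put $U=Q^\circ$ and $D=Q\setminus U$. The set $D$ is a non-empty analytic set of pure dimension $m-1$. Let $\delta$ be the distance to $D$. The developing map makes the universal cover $\tilde U$ an unramified Riemann domain over $\C^m$, and $\delta$ is its boundary distance.

The complement to a hypersurface in a normal space need not be locally Stein. So the next lemma has to use the flat geometry.

\begin{lemma}\label{oka}
The function $-\log\delta$ is psh on $U$.
\end{lemma}

{\bf Proof.} Let $x\in U$ and let $y$ be a nearest point of $D$. Choose flat coordinates $z=(z_1,z')$ along the segment $[xy]$ in which $y=0$ and $x=(\delta(x),0)$. The open ball of radius $\delta(x)$ around $(\delta(x),0)$ maps to $U$ by a local isometry $j$. Near $0$ this map carries the Euler field of $\C^m$ to $e_y$, since both fields have derivative ${\rm Id}$ and they agree along the segment.

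Using dilatations, extend the germ of $j$ at $0$ to a local isometry of the half-space $\{{\rm Re}\,z_1>0\}$ into $C_y^\circ$. Using the flow of $Je_y$, extend it further to a local isometry $\hat\jmath$ from the universal cover of $\{z_1\ne0\}$ to $C_y^\circ$. As $z_1\to0$ the maps $\hat\jmath(z_1,\cdot)$ converge uniformly to a holomorphic map $\Psi:\C^{m-1}\to C_y$.

We claim that $\Psi$ takes values in $D$. Otherwise $S=\Psi^{-1}(D)$ is a proper analytic subset of $\C^{m-1}$. Near a point $(0,z')$ with $z'\notin S$ the map $\hat\jmath$ takes values in a flat chart, and so is single-valued. Then it is single-valued everywhere, and defines a holomorphic map $\C^m\to C_y$ with $r\circ\hat\jmath=|z|$. This map is proper, hence finite and surjective. The preimage of $D$ is $\{0\}\times S$, of dimension at most $m-2$. This contradicts $\dim D=m-1$ and proves the claim.

It follows that for $(z_1,z')$ close to $x$ the segment from $(z_1,z')$ to $(0,z')$ defines a path in $Q$ ending on $D$. So $-\log\delta\ge-\log|z_1|$ near $x$, with equality at $x$. A continuous function that has a pluriharmonic lower support at every point is psh. \qed

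For $x\in\tilde U$ and $v\in\C^m$ let $1/h(x,v)$ be the radius of the largest disc in $\C$, centered at $0$, on which $t\mapsto x+tv$ lifts to $\tilde U$. By Lemma \ref{oka} the domain $\tilde U$ is pseudoconvex. For a pseudoconvex Riemann domain the function $\log h$ is psh on $\tilde U\times\C^m$ [JP, Section 2.2]. Put
$$\psi(x)=\int_{|v|=1}\log\big(1+h(x,v)^2\big)\,dv,$$
where $dv$ is the invariant probability measure on the sphere. The holonomy is unitary, so $\psi$ is a $\Gamma'$-invariant psh function on $U$. It satisfies
\begin{equation}\label{growth}
0\le\psi\le\log(1+\delta^{-2}).
\end{equation}

\begin{proposition}\label{positive}
The function $\psi$ is strictly psh on some open set.
\end{proposition}

{\bf Proof.} Develop the simplices of $Q$ along all paths in $U$. The singular faces span a countable family of hyperplanes $\{\zeta=0\}$, where $\zeta$ is affine and $|d\zeta|=1$. By Theorem \ref{analytic} the simplices of $Q_{m-2}$ lie in a countable family of complex affine subspaces of codimension $2$. Choose $x\in\tilde U$ whose image lies on none of these hyperplanes and subspaces, and such that the numbers $|\zeta(x)|$ are distinct for distinct hyperplanes.

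For almost every $v$ the line $x+\C v$ misses all the subspaces of codimension $2$, and the numbers $|\zeta(x)/d\zeta(v)|$ are distinct. Take such a $v$ with $h(x,v)>0$. The maximal disc extends to a continuous map of the closed disc to $Q$, and its boundary meets $D$. By the choice of $v$ this happens at exactly one point, where $Q$ is the product of $\C^{m-1}$ and a $2$-cone, and the disc is transverse to the face. If $\{\zeta=0\}$ is the corresponding hyperplane, then
\begin{equation}\label{visible}
h(x',v')=\left|\frac{d\zeta(v')}{\zeta(x')}\right|\quad\text{for all }(x',v')\text{ close to }(x,v).
\end{equation}

We claim that the forms $d\zeta$ occurring in (\ref{visible}) span $(\C^m)^*$. Let $w$ be a vector on which they all vanish. Either $h(x,\cdot)\equiv0$, or the psh function $\log h(x,\cdot)$ is finite almost everywhere and belongs to $W^{1,1}_{\rm loc}$. In the second case (\ref{visible}) shows that its derivatives along $w$ and $iw$ vanish almost everywhere. So in both cases $h(x,\cdot)$ is invariant under translations by $\C w$.

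The branch of the inverse of the developing map at $x$ is defined on $x+\{v:h(x,v)<1\}$. We have just seen that this set contains $x'+\C w$ for all $x'$ close to $x$. Hence the function $\log h(\cdot,w)$ equals $-\infty$ on an open set, and therefore on all of $\tilde U$. So no complex line parallel to $w$ ever meets $D$. This means that $w$, transported along any path, is tangent to every singular face. By Lemma \ref{factor} we get $w=0$, which proves the claim.

Choose $m$ linearly independent forms $d\zeta_i$ as in (\ref{visible}). Each of them describes $h$ on an open set of unit vectors, for all $x'$ close to $x$. For a constant $c\neq0$ the form $dd^c\log(1+|c/\zeta|^2)$ is a positive multiple of $i\,d\zeta\wedge d\bar\zeta$. The remaining unit vectors contribute a psh function to $\psi$. So $dd^c\psi\ge\varepsilon\sum i\,d\zeta_i\wedge d\bar\zeta_i$ near $x$ for some $\varepsilon>0$. \qed

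\subsection{Proof of Theorem \ref{algebraic} and Corollary \ref{cor}}

We use the following criterion, due to Boucksom [Bo] for K\"ahler manifolds and to Popovici [Po] in general.

\medskip
{\bf Theorem [Bo, Po].} Let $L$ be a line bundle on a compact complex manifold of dimension $m$. Suppose that $c_1(L)$ contains a closed positive current whose absolutely continuous part $T_{ac}$ satisfies $\int T_{ac}^m>0$. Then $L$ is big, and so the manifold is Moishezon.
\medskip

{\bf Proof of Theorem \ref{algebraic}.} Let $D_B\subset B$ be the image of $D$. Take a resolution $\pi:X\to B$ and a divisor $F\subset X$ containing the preimage of $D_B$, such that $X\setminus F$ maps isomorphically to an open set over which $Q\to B$ is unramified. Then $\psi$ defines a psh function on $X\setminus F$.

Let $s$ be a local equation of $F$ and let $g_i$ be local generators of the ideal of $D_B$. By Corollary \ref{holder} we have $\max|g_i|\le c_1\delta^a$ for some $a>0$. By the Nullstellensatz $|s|^M\le c_2\max|g_i\circ\pi|$ for some $M$. Together with (\ref{growth}) and the compactness of $X$, this gives an integer $N$ such that all the functions $\psi+N\log|s|^2$ are locally bounded above.

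These functions therefore extend across $F$ as psh functions. They are the local weights of a singular metric on $\mathcal O(NF)$. Its curvature is a positive current, proportional to $dd^c\psi$ outside $F$. By Proposition \ref{positive} the criterion applies, and $B$ is Moishezon. \qed

{\bf Proof of Corollary \ref{cor}.} 1) A projective resolution $\hat P$ of $P$ is K\"ahler by Theorem \ref{kahler}. We can take it to be an isomorphism over the smooth open set $P\setminus P_{n-2}$. The map $\pi_1(P\setminus P_{n-2})\to\pi_1(\hat P)$ is surjective. Its composition with $\pi_1(\hat P)\to\pi_1(P)$ is bijective, because $P_{n-2}$ has real codimension at least $4$ in the $PL$ manifold $P$. So $\pi_1(\hat P)=\pi_1(P)$.

2) Suppose that $k>0$. Then every tangent cone splits off a line. All fibres of the proper holomorphic map $P\to B$ have zero Euler characteristic, so $\chi(P)=0$. Finally, the kernel of $\Gamma\to\Gamma'$ has finite index in $\Gamma_q$, and so is a crystallographic group in $\C^k$. By Bieberbach's theorem its translations form a normal subgroup $\mathbb Z^{2k}$ of $\Gamma$. Thus each of the three assumptions implies $k=0$. A K\"ahler Moishezon space that is smooth or has rational singularities is projective, by the theorems of Moishezon and Namikawa [Na].

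3) This is a special case of 2). \qed

\section{From flat K\"ahler metrics to polyhedra}

In this section we prove Theorem \ref{converse}. Its last assertion follows from Theorems \ref{analytic} and \ref{kahler}. For the main assertion we construct an Euler field near every point, as is done for surfaces in [P, Theorem 4.13]. We then apply the following result.

\medskip
{\bf Theorem [LP].} A compact length space is polyhedral if every point has a neighborhood isometric to a neighborhood of the vertex of a Euclidean cone, with the point corresponding to the vertex.
\medskip

Let $n=\dim X$. Fix a projective resolution $\pi:\tilde X\to X$ that is an isomorphism over $X\setminus Z$ and such that $F=\pi^{-1}(Z)$ is a simple normal crossing divisor. The manifold $\tilde X$ has a K\"ahler form $\kappa$. We denote the pull-back of $\omega$ again by $\omega$.

\subsection{The developing map on the resolution}

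\begin{lemma}\label{local}
Let $a\in\tilde X$, and let $z$ be coordinates centered at $a$ in which $F=\{z_1\cdots z_l=0\}$. Near $a$ the flat metric has a developing map $(w_1,\dots,w_n)$ with
$$w_j=z_1^{\lambda_{j1}}\cdots z_l^{\lambda_{jl}}f_j(z),\qquad 0\le\lambda_{ji}<1,\qquad w_j(a)=0,$$
where the $f_j$ are holomorphic. The continuous function $\rho_a=\sum|w_j|^2$ is a potential of the current $\omega$.
\end{lemma}

{\bf Proof.} The fundamental group of the complement to $F$ in a polydisc is abelian, so the unitary holonomy is diagonal. Hence $\omega=\frac i2\sum\theta_j\wedge\bar\theta_j$, where $\theta_j$ is a closed form equal to $z^{\lambda_j}$ times a single-valued holomorphic form. Since $\omega$ is a positive current, the $\theta_j$ are square integrable near $a$.

Expand $\theta_j$ in a Laurent series. Each homogeneous term is closed, so it is either a multiple of some $d(z^\mu)$ or a constant combination of the forms $dz_i/z_i$. The terms are orthogonal in $L^2$ of a polydisc, so each is square integrable. This excludes the logarithmic terms and forces $\mu_i\ge0$ for all $i$. Integrating we get $w_j$.

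The difference between $\rho_a$ and a bounded local potential of $\omega$ is bounded and pluriharmonic outside $F$. So it is pluriharmonic. \qed

In particular, near $a$ the flat metric is bounded by a multiple of $\sum|z_i|^{2c-2}|dz_i|^2$ for some $c>0$. So the complement to $F$ in a small polydisc has finite intrinsic diameter.

\begin{lemma}\label{null}
Let $S\subset\tilde X$ be an irreducible analytic subset. Outside a proper analytic subset of $S$ the restriction $\omega|_S$ is smooth, and its kernel is the kernel of $d\pi|_S$. Consequently, $\pi$ is constant on every holomorphic disc on which $\omega$ vanishes.
\end{lemma}

{\bf Proof.} Remove from $S$ its singular points and the components of $F$ that do not contain it. On the rest, the $w_j$ restrict to locally holomorphic functions, so $\omega|_S$ is smooth. The forms $z^{-\lambda_j}dw_j$ are meromorphic, so the rank of $\omega|_S$ is constant outside a proper analytic subset of $S$.

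Let $d=\dim\pi(S)$. Since $\omega$ has bounded potentials, its Bedford--Taylor products put no mass on proper analytic subsets [BT], and
$$\int_S\omega^d\wedge\kappa^{\dim S-d}=\int_S\pi^*\omega_0^d\wedge\kappa^{\dim S-d}>0 .$$
So the general rank is at least $d$. On the other hand, $\omega$ vanishes on the fibres of $\pi$, because its potentials come from $X$. This proves the first claim. For the second, apply the first to the smallest analytic subset of $\tilde X$ containing the disc. \qed

\begin{lemma}\label{normalform}
Let $H\subset Z$ be an irreducible hypersurface. Near every point of $H$ outside a proper analytic subset there are coordinates in which $H=\{z_1=0\}$ and the developing map is $(z_1^\beta,z_2,\dots,z_n)$ with $\beta>0$.
\end{lemma}

{\bf Proof.} At a general point of $H$ the space $X$ is smooth and $\pi$ is an isomorphism. By Lemma \ref{null} the form $\omega|_H$ has rank $n-1$ there. A function $w_j$ with a non-zero exponent vanishes on $H$, so there is at most one such function, say $w_1$.

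If all exponents are zero, the developing map is holomorphic and immerses $H$. If it is unramified we take $\beta=1$. Otherwise, by condition b), a unitary change of the $w_j$ makes $w_1$ vanish on $H$.

So if $\beta=1$ does not apply, then at a general point $w_1$ is a positive power of an equation of $H$, while $w_2,\dots,w_n$ restrict to coordinates on $H$. \qed

\subsection{Construction of the Euler field}

Fix $x\in X$. The fibre $A=\pi^{-1}(x)$ is compact and connected.

{\bf The distance function.} Let $a\in A$. The function $\rho_a$ differs by a pluriharmonic function from a potential pulled back from $X$, so it is pluriharmonic on $A$. It is non-negative and vanishes at $a$. Hence it vanishes on $A$ near $a$.

It follows that $\rho_{a'}=\rho_a$ near any point $a'\in A$ close to $a$. Indeed, both functions are squared norms of developing maps that tend to $0$ at $a'$. So the germs $\rho_a$ glue to a potential $\rho$ of $\omega$ on $\pi^{-1}(W)$, where $W$ is a neighborhood of $x$. Being psh, $\rho$ is constant on the fibres of $\pi$, and descends to a continuous function on $W$.

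The zero set of $\rho$ in $\pi^{-1}(W)$ is analytic, and $\omega$ vanishes on it. By Lemma \ref{null}, $\pi$ maps each of its components to a point. Shrinking $W$ we may assume that $\rho$ vanishes only at $x$, and that all components of $Z\cap W$ pass through $x$.

{\bf The vector field.} On $W\setminus Z$ put $e=\frac12{\rm grad}\,\rho$. In flat coordinates $\rho=|w-p|^2$ for a constant $p$, and $e$ is the real part of a holomorphic field, corresponding to $\sum(w_j-p_j)\partial/\partial w_j$.

Let $H$ be a component of $Z\cap W$ of dimension $n-1$, and use the coordinates of Lemma \ref{normalform}. Then $e$ extends holomorphically across $H$ provided that $\beta=1$ or $p_1=0$. If $\beta$ is not an integer, then $p_1=0$ because $\rho$ is single-valued. If $\beta\ge2$ is an integer, then $|p_1|$ is the distance from $p$ to the hyperplane containing the developed image of $H$. This distance is constant on the connected set of general points of $H$, and is at most $\sqrt\rho$ at each of them. These points accumulate at $x$, so again $p_1=0$.

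Thus $e$ is holomorphic outside an analytic subset of codimension $2$. Since $X$ is normal, $e$ extends to $W$.

\subsection{Proof of Theorem \ref{converse}}

Let $\Phi_t$ be the local flow of $e$ on $W$. We have $\rho\circ\Phi_t=\exp(2t)\rho$. This holds outside $Z$, and it extends by continuity, since a complex orbit not contained in $Z$ meets $Z$ in a discrete set. Put $r=\sqrt\rho$. Choose $\varepsilon$ and shrink $W$ so that $W_\varepsilon=\{r<\varepsilon\}$ is relatively compact in $W$. On $W_\varepsilon$ the flow exists for all $t\le0$, it contracts $W_\varepsilon$ to $x$, and $\Phi_t^*\omega=\exp(2t)\omega$.

Let $U\supset X\setminus Z$ be the largest open set on which $X$ is smooth and $\omega$ is a smooth K\"ahler form. It has the same completion $P$ as $X\setminus Z$, and it is preserved by the flow. The function $r$ has unit gradient on $U\cap W_\varepsilon\setminus x$. So on this set the metric is a Riemannian cone $dr^2+r^2g_L$ over a manifold $L$. The manifold $L$ is connected because $X$ is normal.

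The compact set $\pi^{-1}(\overline{W}_{\varepsilon/2})$ is covered by finitely many polydiscs as in Lemma \ref{local}. Hence $U\cap W_{\varepsilon/2}$ has finite diameter in the length metric of $U\cap W_\varepsilon$. Applying the flow, we see that the diameter of $U\cap W_t$ tends to $0$ with $t$. As $x$ was arbitrary, the inclusion $U\subset P$ extends to a continuous map $X\to P$.

This map is surjective because $X$ is compact. It is injective because a path from a point near $x$ to a point outside $W_t$ has length at least $t-r$, where $r$ is evaluated at the initial point. So it is a homeomorphism. A small ball around $x$ in $P$ is isometric to a ball around the vertex of the Euclidean cone over the completion of $L$. By Theorem [LP] the space $P$ is polyhedral.

The set $Z$ has dimension at most $2n-2$ and does not disconnect open subsets of $X$. So $P$ is normal, and $J$ extends to a parallel complex structure on $P^\circ$. A singular face lies in $Z$, and for dimension reasons it contains points at which Lemma \ref{normalform} applies. So it is a piece of a complex hyperplane, and $P$ is a $PK$ space.

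Finally, sections of $\mathcal O_P$ are continuous and holomorphic outside $Z$, so they are holomorphic on $X$. Thus $X\to P$ is a holomorphic homeomorphism of normal spaces, that is, a biholomorphism. \qed

\section{A polyhedral symplectic manifold without smoothing}

In this section we prove Theorem \ref{symplectic}. We first recall the definition from [P, Section 8].

Consider a triangulated $4$-manifold with an affine structure outside the $2$-skeleton, which is standard on every $4$-simplex and has holonomy in $Sp(4,\R)$. Let $N_\varepsilon$ be the $\varepsilon$-neighborhood of the $1$-skeleton. Outside $N_\varepsilon$ the parallel symplectic form is smoothed along the $2$-faces to a symplectic form $w$. The manifold is {\it polyhedral symplectic} if $c_1(w)$ vanishes on every closed surface in $N_{2\varepsilon}\setminus N_\varepsilon$.

Our example is a double cover of a torus, branched along a surface with one positive and one negative vertical tangency. It is a polyhedral version of an achiral Lefschetz fibration. For a related flexibility of conical symplectic singularities see [EM].

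{\bf The construction.} Let $B_1,B_2$ be two flat elliptic curves, and let $w_0$ be the K\"ahler form on $T^4=B_1\times B_2$. Choose a continuous function $f:B_1\to\C$ with exactly two zeros, near which it equals $z$ and $\bar z$ in local coordinates. Let $q:S\to B_1$ be the double cover defined by $\sqrt f$. It has two ramification points, so $\chi(S)=-2$.

Approximate $\sqrt f$ by a piecewise linear function $s:S\to\C$ that changes sign under the deck involution, vanishes only at the ramification points, and is a local homeomorphism near them. Identify a small disc in $\C$ with a disc in $B_2$. For small $\tau>0$ the map $(q,\tau s)$ embeds $S$ in $T^4$ as a polyhedral surface $\Sigma$.

This surface is locally flat: it is locally a graph over $B_2$ near the ramification points, and over $B_1$ elsewhere. If $\tau$ is small enough, $w_0$ is positive on every triangle of $\Sigma$, for the orientation of $S$. The class of $\Sigma$ is $2[B_1\times{\rm pt}]$. So there is a double cover $p:M\to T^4$ branched along $\Sigma$, and $M$ is a closed $PL$ manifold. Triangulate $T^4$ with $\Sigma$ as a subcomplex, and pull back to $M$ the triangulation and the affine structure. The holonomy is trivial.

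{\bf The manifold $M$ is polyhedral symplectic.} Let $R=p^{-1}(\Sigma)$. Smoothing is needed only along the faces of $R$. Near such a face $\Pi$ use the splitting $\R^4=\Pi\oplus\Pi^{w_0}$ and a linear complex coordinate $\zeta$ on the second factor, in which $w_0=w_\Pi+dd^c|\zeta|^2$. The cover is given by $\zeta=z^2$, and $p^*w_0=w_\Pi+dd^c|z|^4$. To obtain $w$ we replace the last term by a positive form that agrees with it outside a small disc.

Away from $R$ the canonical bundle of $w$ is trivialized by the pull-back of a constant form on $T^4$. Since $d\zeta=2z\,dz$, this section has a simple zero along $R$. The faces of $R$ are coherently oriented by $w_0$. So $-c_1(w)$ is the restriction of the class in $H^2(M)$ dual to $R$. A closed surface in $N_{2\varepsilon}$ is homologous to zero, because $N_{2\varepsilon}$ retracts to a graph. Hence $c_1(w)$ vanishes on it.

{\bf The manifold $M$ is not almost complex.} The formulas for a double branched cover [Hi] give
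$$\chi(M)=2\chi(T^4)-\chi(\Sigma)=2,\qquad {\rm sign}(M)=2\,{\rm sign}(T^4)-\tfrac12\,\Sigma\cdot\Sigma=0 .$$
For a closed almost complex $4$-manifold the number $\chi+{\rm sign}$ is divisible by $4$. This fails for both orientations of $M$. \qed

The flat metric of $T^4$ lifts to a polyhedral metric on $M$ with trivial holonomy. For small $\tau$ its singular faces are arbitrarily close to complex lines. So the condition on faces in Definition 1.1 cannot be relaxed to an approximate one.

\section{Further questions and directions}

One question about $PK$ metrics from [P, Section 8] remains open: we know no smooth projective variety that fails to carry a $PK$ metric. Theorem \ref{cones} gives an obstruction for singular varieties, since all singularities of a $PK$ space are quasi-homogeneous. Theorem \ref{converse} restates the smooth case as a problem about flat unitary connections. We expect that a very general hypersurface of large degree has no $PK$ metric.

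In Theorem \ref{algebraic} we obtain a Moishezon base. The singularities of a $PK$ manifold need not be rational, and we do not know whether a closed $PK$ manifold with $\N=0$ is always projective.

It would be natural to extend our results to Thurston's cone manifolds [Th] modelled on $\C H^n$ or $\C P^n$ with holomorphic faces. Their tangent cones are $PK$ cones, so Theorem \ref{cones} should provide the local models.

Finally, the definition of a polyhedral symplectic manifold imposes a condition along the edges and none at the vertices. One can ask whether the smoothing conjecture becomes true if the links of the vertices are required to carry tight contact structures.

\end{document}
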